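\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\Geo}{\mathcal{S}^{\mathrm{geo}}}
\newcommand{\Min}{\mathcal{S}^{\mathrm{min}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qquand}{\qquad\text{and}\qquad}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{The Sard conjecture in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that the Sard conjecture on Martinet surfaces is false for smooth distributions: on a three-dimensional manifold, the singular curves issuing from a point can cover a set of positive area, and so can the singular geodesics. For length minimizing singular curves the conjecture is proved for every smooth sub-Riemannian structure of rank two. Their endpoints form a set of Hausdorff dimension at most $3/2$, and this bound is optimal.
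\end{abstract}

\maketitle

\section{Introduction}
\label{introduction}
The calculus of variations for curves tangent to a distribution differs from the unconstrained one in a basic respect: the set of admissible curves with given endpoints need not be a manifold. The curves responsible for this are the critical points of the endpoint map, known as singular or abnormal curves. They can minimize length without satisfying the geodesic equations~\cite{Mo94,LiuSussmann}. Since the endpoint map is defined on a space of infinite dimension, Sard's theorem does not apply to it, and the size of its set of critical values is one of the central problems of sub-Riemannian geometry~\cite{Agrachev,Tour,RiTr}.

The first case to be understood is that of a bracket generating distribution of rank two on a manifold of dimension three. Here the nonconstant singular curves are the horizontal curves contained in a closed set $\Sigma$, the Martinet surface, which has volume zero. The relevant measure is therefore the area. The \emph{Sard conjecture in dimension three} asserts that the set of points reached by singular curves from a given point has zero two-dimensional Hausdorff measure (see~\cite{BeRi}).

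I.\ Zelenko and M.\ Zhitomirskii~\cite{ZeZh} established this property for generic distributions. A.\ Belotto da Silva and L.\ Rifford~\cite{BeRi} proved it when the Martinet surface is smooth, and for a class of singular analytic Martinet surfaces. The analytic case was completed in~\cite{BFPR}, where the set in question is shown to have Hausdorff dimension at most one. To our knowledge, the case of a general smooth distribution has remained open, even for singular curves which minimize the length.

The aim of this paper is to settle both questions. We will see that the conjecture is false, that it is true for minimizers, and that the optimal bound for the dimension in the latter case is $3/2$. Our examples do not contradict the form of the Sard conjecture which is stated in arbitrary dimension, and which only asks for volume zero.

\subsubsection*{Results and organization of the paper}
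For a point $o$, let
\[
\Min(o)\subset\Geo(o)\subset\Sing(o)
\]
be the sets of endpoints of the singular curves from $o$ which are, respectively, length minimizing, locally length minimizing, and arbitrary. The standard facts that we need are collected in section~\ref{preliminaries}.

In section~\ref{counterexample} we construct a smooth distribution of step four on $\Real^3$ for which $\Sing(0)$ contains a nonempty open subset of the Martinet surface (theorem~\ref{false}). No smaller step is possible. The surface has two sheets which separate and meet again infinitely many times, and at every separation a singular curve chooses one binary digit of its final height. The idea of filling an interval with critical values by means of independent binary choices is that of I.\ Kupka's counterexample to Sard's theorem in Hilbert space~\cite{Kupka}; see also~\cite{LeRiTi}. What we show is that it can be realized by an endpoint map in dimension three.

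In section~\ref{minimizers} we prove that, for every smooth structure, $\Min(o)$ has $\sigma$-finite Hausdorff measure of dimension $3/2$ (theorem~\ref{upper}). The proof uses that, at the endpoint of a singular minimizer which is not normal, the distance falls steeply on one side of the distribution. One-sided derivatives of the distance were used by L.\ Rifford~\cite{Ri23} to obtain sets of volume zero in any dimension. Here the rate of the fall is used to count boxes on the Martinet surface.

Finally, in section~\ref{cantor} we construct a Cantor set of singular curves, all of which are length minimizing. It follows that the exponent $3/2$ cannot be lowered (theorem~\ref{sharp}), and that $\Geo(o)$ can have positive area (theorem~\ref{geodesics}). The comparison with competitors follows the pattern of~\cite{Mo94,LiuSussmann}, with the additional difficulty that a competitor may change sheet infinitely many times. Minimizers on a singular Martinet surface also appear in~\cite{NotSmooth}, and branching geodesics in~\cite{MiRi,RiSiTe}.

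\medskip

\paragraph*{\textit{Notation}}
Smooth means $C^\infty$, and manifolds are connected and second countable. The Hausdorff measure of dimension $s$, with respect to an auxiliary Riemannian metric, is written $\Hm^s$. None of our statements depends on the choice of that metric. A dot denotes the derivative with respect to time, and a prime on a function of one variable denotes its derivative.

\section{Preliminaries}
\label{preliminaries}

\subsubsection*{The endpoint map}
Let $M$ be a manifold of dimension three and let $D\subset TM$ be a smooth subbundle of rank two with a smooth inner product. We always assume that $D$ is bracket generating. We say that $D$ has step $j$ if $j$ is the least integer such that the brackets of length at most $j$ of sections of $D$ span every tangent space. We refer to~\cite{ABB,RiBook} for the facts which follow.

One can choose sections $X_1,\dots,X_l$ of $D$ such that the norm of every $v\in D$ is the minimum of $|u|$ among the $u\in\Real^l$ with $v=\sum u_iX_i$. Fix $o\in M$. The controls $u\in L^2([0,1],\Real^l)$ for which the solution of
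\[
\dot\gamma=\sum_i u_iX_i(\gamma),\qquad \gamma(0)=o
\]
exists on $[0,1]$ form an open set $\U$, and these solutions are the horizontal curves from $o$. The endpoint map $E\colon\U\to M$, $E(u)=\gamma(1)$, is smooth. The image of $d_uE$ depends only on the curve $\gamma$ and contains $D_{E(u)}$. The curve is \emph{singular} if $d_uE$ is not surjective. In our dimension this means that
\begin{equation}
\label{image}
\operatorname{Im} d_uE=D_{E(u)}.
\end{equation}

\subsubsection*{Minimizers}
Put $J(u)=\frac12\|u\|_{L^2}^2$ and
\[
e(m)=\inf\{J(u)\mid E(u)=m\},
\]
which is one half of the square of the sub-Riemannian distance from $o$ to $m$. A length minimizing horizontal curve from $o$ to $m$, parametrized with constant speed, has a control $u$ with $J(u)=e(m)$. A \emph{geodesic} is a horizontal curve which is length minimizing on a neighborhood of every value of the parameter.

A control $u$ is \emph{normal} if $d_uJ$ vanishes on $\ker d_uE$. Normal controls are given by the sub-Riemannian Hamiltonian flow: there is a smooth map $\lambda\mapsto u_\lambda$, from an open subset of $T_o^*M$ to $\U$, whose image contains all of them.

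\subsubsection*{The Martinet surface}
Let $Y_1,Y_2$ be a local frame of $D$ and let $V$ be a local vector field transverse to $D$. Define the function $h$ by $[Y_1,Y_2]\equiv hV$ modulo $D$. The Martinet surface $\Sigma$ is the closed set given locally by $h=0$. A nonconstant horizontal curve is singular if and only if it is contained in $\Sigma$ (see~\cite{BeRi,RiBook}). The next property is known~\cite{BeRi}, and we include its short proof.

\begin{proposition}
\label{cover}
The set $\Sigma$ is contained in a countable union of smooth embedded surfaces transverse to $D$.
\end{proposition}
\begin{proof}
We can work in the domain of a frame. Let $\mathcal{I}$ be the ideal of smooth functions generated by $h$ and its iterated derivatives along $Y_1$ and $Y_2$. The vector fields which are congruent modulo $D$ to $fV$, with $f\in\mathcal{I}$, form a space stable under the bracket with $Y_1$ and with $Y_2$. Since $D$ is bracket generating, the elements of $\mathcal{I}$ have no common zero. For $m\in\Sigma$ take a shortest word with $Y_{i_1}\cdots Y_{i_k}h(m)\neq0$. Then $k\ge1$, and $f=Y_{i_2}\cdots Y_{i_k}h$ vanishes at $m$. Thus $m$ belongs to the surface $\{f=0,\ Y_{i_1}f\neq0\}$, which is transverse to $D$. There are countably many words.
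\end{proof}

If the step is at most three, the same computation shows that $Y_1h$ or $Y_2h$ is nonzero at every point of $\Sigma$. Then $\Sigma$ is a smooth surface transverse to $D$, singular curves run along the leaves of the line field $D\cap T\Sigma$, and the conjecture holds.

\subsubsection*{Structures defined by a potential}
Given $P\in C^\infty(\Real^2)$, we denote by $D_P$ the distribution on $\Real^3$ spanned by
\[
X=\partial_x\qquand Y=\partial_y+P(x,y)\,\partial_z,
\]
with the inner product for which $X,Y$ are orthonormal. Its horizontal curves are the lifts of plane curves $(x(t),y(t))$ given by $\dot z=P(x,y)\dot y$, and the length of a lift is the Euclidean length of the plane curve. We have $(\operatorname{ad}X)^jY=(\partial_x^jP)\,\partial_z$ for $j\geq1$, and in particular $\Sigma=\{\partial_xP=0\}$.

\subsubsection*{Bump functions}
Let $\varphi(s)$ be equal to $\exp(-1/(s(1-s)))$ on $(0,1)$ and to zero elsewhere, multiplied by the positive constant for which $\int\varphi'^2=2$. For $k\ge1$ put
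\[
I_k=\Bigl[1+\frac1{k+1},\,1+\frac1k\Bigr],\qquad r_k=\frac{1}{k(k+1)}
\qquand
\varphi_k(y)=\varphi\Bigl(\frac{y-\min I_k}{r_k}\Bigr).
\]
The intervals $I_k\subset[1,2]$ have length $r_k$ and disjoint interiors, and $\varphi_k$ is positive exactly on the interior of $I_k$. The derivative of order $j$ of $\varphi_k$ is $O(k^{2j})$. Hence $\sum a_k\varphi_k$ and $\sum a_k\varphi_k^2$ are smooth whenever $a_k$ tends to zero exponentially. Moreover, for every $\beta\in(0,1)$ the function $|\varphi'|+|\varphi''|$ is bounded by a multiple of $\varphi^{1-\beta}$.

\section{Singular curves}
\label{counterexample}

\begin{theorem}
\label{false}
There exists a smooth distribution of rank two and step four on $\Real^3$, whose Martinet surface is the union of two smooth surfaces transverse to the distribution, such that $\Sing(0)$ contains a nonempty open subset of $\Sigma$. In particular $\Hm^2(\Sing(0))>0$.
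\end{theorem}
\begin{proof}
Define $a_k>0$ by
\[
\frac23\int(a_k\varphi_k)^3\,dy=2^{-k}.
\]
Then $a_k^3$ is a constant multiple of $2^{-k}/r_k$, so that $a_k$ tends to zero exponentially. Let $\psi$ be a smooth function which vanishes for $y\le2$ and is positive for $y>2$, and put
\[
g=\psi+\sum_{k\ge1}a_k\varphi_k\qquand P(x,y)=\frac{x^3}{3}-g(y)^2x.
\]
Since $\partial_x^3P=2$, the distribution $D_P$ is bracket generating of step at most four. Near the origin $P=x^3/3$, so that the step is four. Since $\partial_xP=x^2-g^2$, the Martinet surface is the union of the surfaces $x=g(y)$ and $x=-g(y)$, and $X$ is transverse to both.

For a sequence of signs $\sigma_k=\pm1$, consider the horizontal lift from the origin of the smooth plane curve
\[
x=\psi(y)+\sum_{k\ge1}\sigma_ka_k\varphi_k(y),\qquad y\ge0.
\]
It is contained in $\Sigma$, and hence it is singular. As $P(\pm g,y)=\mp\frac23g^3$, its height at $y=2$ is $-\sum_k\sigma_k2^{-k}$, which can be any number in $[-1,1]$. Therefore $\Sing(0)$ contains the set
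\[
\Bigl\{\Bigl(\psi(y),\ y,\ \zeta-\frac23\int_2^y\psi^3\Bigr)\ \Big|\ y>2,\ -1<\zeta<1\Bigr\},
\]
which is open in $\Sigma$.
\end{proof}

\section{Singular minimizers}
\label{minimizers}
We return to a general smooth structure $(M,D)$ and to a fixed point $o$.

\subsection{Adapted charts}
Let $S$ be a smooth embedded surface transverse to $D$. Near any of its points, choose coordinates $(y,z)$ on $S$ such that $\partial_y$ spans $D\cap TS$. Extend them by the flow of a section of $D$ transverse to $S$, and let $x$ be the time of that flow. After rescaling we obtain a chart of the following kind.

\begin{definition}
An adapted chart is a chart $(x,y,z)\colon U\to(-1,1)^3$ such that $D=\ker dz$ at every point of the square $S_U=\{x=0\}$.
\end{definition}

By proposition~\ref{cover}, the Martinet surface is covered by countably many squares $S_U$. We fix one of them, and we use $(y,z)$ as coordinates on it.

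\begin{definition}
For an integer $n\ge1$, let $A_n^+$ be the set of points $m=(y,z)\in S_U$ such that $e(m)\le n$ and
\begin{equation}
\label{fall}
e(y+a,z+\zeta)\le e(y,z)-\sqrt{\zeta/n}
\end{equation}
whenever $(y+a,z+\zeta)\in S_U$ and $na^2\le\zeta\le1/n$. The set $A_n^-$ is defined in the same way, with the coordinate $-z$ in place of $z$.
\end{definition}

\begin{proposition}
\label{steep}
Let $u$ be a control of a singular curve from $o$ to $m\in S_U$, with $J(u)=e(m)$. If $u$ is not normal, then $m\in A_n^+\cup A_n^-$ for some $n$.
\end{proposition}
\begin{proof}
Write $m=(y_0,z_0)$. By~\eqref{image}, the differential of $z\circ E$ vanishes at $u$, while that of $(x\circ E,y\circ E)$ is surjective and has kernel $\ker d_uE$. Since $d_uJ$ does not vanish on this kernel, the map $(x\circ E,y\circ E,J)$ is a submersion at $u$. Hence there are $s_0>0$ and a smooth family of controls $u(a,s)$, defined for $|a|,|s|\le s_0$, such that $u(0,0)=u$,
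\[
E(u(a,s))=\bigl(0,\ y_0+a,\ z_0+\phi(a,s)\bigr)
\qquand
J(u(a,s))=e(m)-s.
\]
The smooth function $\phi$ and its differential vanish at the origin, so that
\[
|\phi(a,s)|\le C(a^2+s^2)
\]
for some $C>0$. Moreover $\phi(0,s_0)\ne0$, because otherwise $u(0,s_0)$ would reach $m$ with energy less than $e(m)$. Changing $z$ into $-z$ if necessary, we can assume that $\phi(0,s_0)>0$. Take $n\ge\max\{2C,e(m),1/s_0\}$ so large that $\phi(a,s_0)\ge1/n$ for $|a|\le1/n$.

Let $na^2\le\zeta\le1/n$. Then $|a|\le1/n$ and $Ca^2\le\zeta/2$, whence
\[
\phi(a,0)\le\zeta\le\phi(a,s_0).
\]
Thus $\phi(a,s)=\zeta$ for some $s\in[0,s_0]$. From $\zeta\le\zeta/2+Cs^2$ we get $s\ge\sqrt{\zeta/n}$, and the control $u(a,s)$ gives~\eqref{fall}.
\end{proof}

\begin{proposition}
\label{count}
The sets $A_n^+$ and $A_n^-$ have finite $\Hm^{3/2}$ measure, computed in the coordinates $(y,z)$.
\end{proposition}
\begin{proof}
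It is enough to consider a subset $B\subset A_n^+$ on which $z$ varies in an interval of length $1/n$. Given $0<\delta<1$, cover $S_U$ by at most $3/\delta$ strips, in each of which $y$ varies by at most $\delta$. Let $m_0,\dots,m_j$ be points of $B$ in one strip whose heights satisfy $z_{i+1}-z_i\ge n\delta^2$. By~\eqref{fall} we have $e(m_{i+1})\le e(m_i)-\delta$. Since $0\le e\le n$ on $B$, it follows that $j\le n/\delta$.

Taking a maximal family of this kind, we see that the part of $B$ in the strip is covered by at most $1+n/\delta$ rectangles with sides $\delta$ and $2n\delta^2$. Each rectangle is covered by $O(\delta^{-1})$ squares of side $\delta^2$. Altogether $B$ is covered by $O(\delta^{-3})$ squares of side $\delta^2$, with a constant depending only on $n$. Letting $\delta\to0$ gives the result.
\end{proof}

\subsection{The dimension bound}

\begin{theorem}
\label{upper}
Let $D$ be a smooth bracket generating distribution of rank two, with a smooth inner product, on a manifold of dimension three. For every point $o$, the set $\Min(o)$ is a countable union of sets of finite $\Hm^{3/2}$ measure. In particular, its Hausdorff dimension is at most $3/2$ and $\Hm^2(\Min(o))=0$.
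\end{theorem}
\begin{proof}
Since $\Min(o)\subset\Sigma\cup\{o\}$, it suffices to treat the points $m\neq o$ of $\Min(o)$ in one square $S_U$, and we can measure them in the coordinates $(y,z)$. Such a point is the endpoint of a singular curve with a control $u$ satisfying $J(u)=e(m)$. The points for which $u$ is not normal are covered by propositions~\ref{steep} and~\ref{count}.

If $u$ is normal, then $u=u_\lambda$ for some $\lambda$. By~\eqref{image}, $\lambda$ is a critical point of the smooth function $\lambda\mapsto z(E(u_\lambda))$, which is defined on an open subset of $T_o^*M\simeq\Real^3$. The critical values of a function of class $C^k$ on an open subset of $\Real^3$ form a set of $\Hm^{3/k}$ measure zero~\cite[3.4.3]{Federer}. Taking $k=6$, we find that $m\in(-1,1)\times K$, where $K$ does not depend on $m$ and $\Hm^{1/2}(K)=0$. If $K$ is covered by intervals of lengths $\delta_i<1$, then $(-1,1)\times K$ is covered by using at most $3/\delta_i$ squares of side $\delta_i$ for each $i$. Hence $\Hm^{3/2}((-1,1)\times K)=0$.
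\end{proof}

\section{A Cantor set of minimizers}
\label{cantor}
To obtain minimizers we replace the cubic potential of section~\ref{counterexample} by a double well. On each interval $I_k$, one of the two valleys is straight, and the other is longer and slightly deeper.

\subsection{The construction}
Fix $\rho\in(0,1/4)$. Choose $p\in(2,3)$ so close to $2$ that $\mu=\rho^{1/p}<1/2$, and put
\[
\alpha=\frac{p+1}{6},\qquad\text{so that}\qquad \frac12<\alpha<\frac p4<1.
\]
We can then fix $q$, and $\beta\in(0,1)$, such that
\begin{equation}
\label{exponents}
\frac p\alpha<q<2p,\qquad \alpha(2-\beta)>1\qquand \frac{p}{4+\beta}\ge\alpha.
\end{equation}
Let $g_k=(r_k\mu^k)^{1/2}\varphi_k$, and define $\theta_k>0$ by
\[
\int\theta_k\varphi_k^2\,g_k^4\,dy=\rho^k.
\]
Then $\theta_k$ is a constant multiple of $r_k^{-3}\mu^{(p-2)k}$, and it tends to zero exponentially. For a large integer $N$ we consider the smooth functions
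\begin{gather}
g=\sum_{k\ge N}g_k,\qquad \theta=\sum_{k\ge N}\theta_k\varphi_k^2,\notag\\
\label{potential}
P(x,y)=x^2(x-g)^2-\theta\,g\,x^2(3g-2x),
\end{gather}
where $g$ and $\theta$ are evaluated at $y$. We have $\partial_x^4P=24$, and $P=x^4$ near the origin, so that $D_P$ has step five. Moreover
\[
\partial_xP=2x(x-g)(2x-g+3\theta g),\qquad P(0,y)=0\qquand P(g,y)=-\theta g^4.
\]

For a sequence $\eps=(\eps_k)_{k\ge N}$ of zeros and ones, put $\xi_\eps=\sum\eps_kg_k$, and let $\gamma_\eps$ be the horizontal lift from the origin of the graph $x=\xi_\eps(y)$, $0\le y\le3$. It is a smooth singular curve. Its length and its height for $2\le y\le3$ are
\[
L_\eps=3+\sum_{k\geq N}\eps_k\ell_k\qquand z_\eps=-\sum_{k\geq N}\eps_k\rho^k,
\]
where $\ell_k=\int\bigl((1+g_k'^2)^{1/2}-1\bigr)dy$. Since $\frac12\int g_k'^2=\mu^k$ and $\max|g_k'|\to0$, we have $\ell_k/\mu^k\to1$.

We take $N$ so large that $|g|,|g'|\le1/2$, $\theta\le1/32$ and $L_\eps\le4$ for all $\eps$. In the rest of this section, $c$ and $C$ denote positive constants which depend only on $\rho,p,q,\beta$. In particular they do not depend on $N$. We will use three properties of the construction.

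First, $g_k$ has exponentially small amplitude, while $r_k^{-1}$ grows polynomially. On $I_k$, the function $\theta g^4$ is a constant multiple of $r_k^{-1}\mu^{pk}\varphi_k^6$, and $q<2p<6$. Hence
\begin{equation}
\label{slow}
|g'|+|g''|\le Cg^{1-\beta}\qquand \theta g^4\le Cg^q.
\end{equation}

Second, let $\eps\ne\eta$ be two sequences, and let $k$ be the first index at which they differ. Since $\rho<\mu<1/2$, for large $N$ the terms of index $k$ dominate the sums which give $L_\eps-L_\eta$ and $z_\eta-z_\eps$. These numbers have therefore the sign of $\eps_k-\eta_k$, and absolute values comparable to $\mu^k$ and $\rho^k=\mu^{pk}$, respectively. Thus
\begin{equation}
\label{digits}
\begin{gathered}
L_\eps-L_\eta\ \text{ and }\ z_\eta-z_\eps\ \text{ have the same sign,}\\
c\,|L_\eps-L_\eta|^p\le|z_\eta-z_\eps|\le C\,|L_\eps-L_\eta|^p.
\end{gathered}
\end{equation}

Third, if $x_0$ is a point of $\{0,g(y)\}$ nearest to $x$, then
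\begin{equation}
\label{well}
\bigl|P(x,y)-P(x_0,y)-x^2(x-g)^2\bigr|\le8\theta\,x^2(x-g)^2\le\tfrac14\,x^2(x-g)^2.
\end{equation}
Indeed, for $x_0=0$ the left-hand side is $\theta gx^2(3g-2x)$, with $g\le2(g-x)$ and $3g-2x\le4(g-x)$. For $x_0=g$ it is $\theta g(x-g)^2(g+2x)$, with $g\le2x$ and $g+2x\le4x$.

\subsection{Minimality}

\begin{proposition}
\label{minimal}
If $N$ is large enough, every curve $\gamma_\eps$ is length minimizing.
\end{proposition}
\begin{proof}
Consider a horizontal curve with the same endpoints as $\gamma_\eps$ and with length $L\le L_\eps$. Let $\omega(t)=(x(t),y(t))$, $0\le t\le L$, be its projection to the plane, parametrized by arc length. It goes from $(0,0)$ to $(0,3)$, and
\[
\int_0^LP(x,y)\,\dot y\,dt=z_\eps.
\]
We will show that $\omega$ is the graph of $\xi_\eps$. Functions of $y$ are evaluated at $y(t)$ when they appear along $\omega$. Put
\[
f=|x(x-g)|\qquand Q=\int_0^Lf^2\,dt,
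\]
and let $b$ be the measure of the set of times at which $\dot y<1/2$.

\smallskip
\noindent\textit{The sequence followed by the competitor.}
For $t_1<t_2$ we have
\[
y(t_2)-y(t_1)\ge\tfrac12(t_2-t_1)-\tfrac32b.
\]
Hence $y(t_1)=y(t_2)$ implies $|x(t_1)-x(t_2)|\le3b$. Call a time \emph{central} if $g/4\le x\le3g/4$ at that time; for instance $t=0$ is central. Let $\Gamma$ be the larger of $6b$ and the supremum of $g(y(t))$ over the central times.

For $k\geq N$, the set $\{y\mid g_k(y)>\Gamma\}$ is an interval, possibly empty. Every $y$ in it is attained by $y(t)$, but never at a central time. The corresponding values of $x(t)$ differ by at most $3b<g(y)/2$. Therefore they are either all less than $g(y)/4$, or all greater than $3g(y)/4$. By the compactness of $[0,L]$, each alternative holds on a relatively closed subset of the interval, and so one of them holds on the whole interval. We set $\eta_k=1$ if the interval is nonempty and the second alternative holds, and $\eta_k=0$ otherwise. Write
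\[
\xi=\xi_\eta,\qquad v=x-\xi\qquand \bar v=x-(g-\xi).
\]
Then $f=|v\bar v|$ and $|v-\bar v|=g$. By the choice of $\eta$,
\begin{equation}
\label{side}
\text{at every time,}\qquad |v|\le|\bar v|\quad\text{or}\quad g\le\Gamma.
\end{equation}
We also write $\Delta=L_\eps-L_\eta$ and $Z=z_\eta-z_\eps$.

\smallskip
\noindent\textit{The length.}
Let $T(y)=(\sin\vartheta(y),\cos\vartheta(y))$, with $\vartheta=\arctan\xi'$, be the unit tangent to the graph of $\xi$, and put
\[
W=\frac12\int_0^L|\dot\omega-T|^2\,dt=L-\int_0^L\langle\dot\omega,T\rangle\,dt.
\]
We have $\cos\vartheta\ge3/4$ and $\dot v=\langle\dot\omega-T,(1,-\xi')\rangle$, so that
\begin{equation}
\label{excess}
b\le32\,W\qquand\int_0^L\dot v^2\,dt\le3W.
\end{equation}
Moreover $\langle\dot\omega,T\rangle=\dot v\sin\vartheta+\dot y/\cos\vartheta$. The integral of the second term is $L_\eta$. We integrate the first one by parts, using that $v$ vanishes at both ends and that $|(\sin\vartheta)'|\le|g''|$. With~\eqref{slow}, this gives
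\[
W\le\Delta+C\int_0^Lg^{1-\beta}|v|\,dt.
\]
If $|v|\le|\bar v|$, then $g\le2|\bar v|$ and $|v|\le f^{1/2}$, so that
\[
g^{1-\beta}|v|\le2f^{1-\beta}|v|^\beta\le2f^{1-\beta/2}.
\]
Otherwise $g\le\Gamma$ by~\eqref{side}, and $|v|\le|\bar v|+g\le f^{1/2}+\Gamma$, so that $g^{1-\beta}|v|\le(f^{1/2}+\Gamma)^{2-\beta}$. By H\"older's inequality,
\begin{equation}
\label{length}
W\le\Delta+CQ^{(2-\beta)/4}+C\,\Gamma^{2-\beta}.
\end{equation}

\smallskip
\noindent\textit{The height.}
Put $F=P(x,y)-P(\xi(y),y)$. Since $P(\xi(y),y)\,dy$ is an exact form, $\int_0^LF\dot y\,dt=z_\eps-z_\eta=-Z$. The values of $P$ in the two valleys differ by $\theta g^4$. Hence~\eqref{well}, \eqref{side} and~\eqref{slow} give
\[
|F-f^2|\le\tfrac14f^2+C\,\Gamma^q.
\]
On the other hand $f(0)=0$ and $|\dot f|\le C$, so that $\max f^3\le3\int f^2|\dot f|\,dt\le CQ$. Therefore
\[
\int_0^Lf^2\dot y\,dt\ge\tfrac12Q-\tfrac32\,b\max f^2\ge\tfrac12Q-CQ^{2/3}W.
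\]
Combining these estimates we obtain
\begin{equation}
\label{height}
Q\le-4Z+CQ^{2/3}W+C\,\Gamma^q.
\end{equation}

\smallskip
\noindent\textit{The cost of a change of valley.}
Let $t_0$ be a central time, and assume that $G=g(y(t_0))$ is positive. By~\eqref{slow}, the function $g^\beta$ is Lipschitz with constant $C$. By~\eqref{excess}, $|v(t)-v(t_0)|\le(3W|t-t_0|)^{1/2}$. Hence, for a suitable $c\le1$, both $g$ and $v$ stay within $G/16$ of their values at $t_0$ as long as
\[
|t-t_0|\le\tau=c\min\{G^\beta,\,G^2/W\},
\]
where the second entry is omitted if $W=0$. For these times $y(t)$ stays in the interior of a single interval $I_k$, on which $\xi=0$ or $\xi=g$. It follows that $x$ and $x-g$ stay within $G/8$ of their values at $t_0$, whose absolute values are at least $G/4$. Thus $f\ge G^2/64$ on a subinterval of $[0,L]$ of length $\tau$, and
\[
Q\ge c\min\{G^{4+\beta},\,G^6/W\}.
\]
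Together with~\eqref{excess}, this proves that
\begin{equation}
\label{change}
\Gamma\le C\bigl(W+Q^{1/(4+\beta)}+(QW)^{1/6}\bigr).
\end{equation}

\smallskip
\noindent\textit{Conclusion.}
Put $s=\max\{W,Q^{1/p}\}$. We have
\[
\int_0^L|\dot\omega-(0,1)|^2\,dt=2(L-3)\le2\sum_{k\ge N}\ell_k,
\]
and $\max|g'|$ tends to zero as $N\to\infty$. Hence $W$, $\max|x|$ and $s$ tend to zero as $N\to\infty$, uniformly in $\eps$ and in the competitor. In particular we can assume that $s\le1$.

By~\eqref{change} and~\eqref{exponents} we have $\Gamma\le Cs^\alpha$. Since $p/4>\alpha$, the error terms in~\eqref{length} are then bounded by $Cs^{\alpha(2-\beta)}$. Those in~\eqref{height} are bounded by $Cs^{1+2p/3}+Cs^{\alpha q}$. Now $\alpha(2-\beta)>1$, $1+2p/3>p$ and $\alpha q>p$. So there is $\delta>0$, depending only on $p,q,\beta$, such that
\begin{equation}
\label{final}
0\le W\le\Delta+Cs^{1+\delta}\qquand 0\le Q\le-4Z+Cs^{p(1+\delta)}.
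\end{equation}
If $\Delta\le0$, the first inequality gives $|\Delta|\le Cs^{1+\delta}$. If $\Delta>0$, then $Z\ge c\Delta^p$ by~\eqref{digits}, and the second inequality gives the same bound. In both cases $|Z|\le Cs^{p(1+\delta)}$, again by~\eqref{digits}. Substituting in~\eqref{final} we find that $s\le Cs^{1+\delta}$.

For $N$ large this forces $s=0$. Then $\Delta=0$, so that $\eta=\eps$, and $W=0$, so that $\omega$ is the graph of $\xi_\eps$. In particular $L=L_\eps$.
\end{proof}

\subsection{Consequences}
We first deduce that theorem~\ref{upper} is optimal.

\begin{theorem}
\label{sharp}
For every $d<3/2$ there exists a smooth sub-Riemannian structure of rank two and step five on $\Real^3$ for which $\Min(0)$ has Hausdorff dimension greater than $d$.
\end{theorem}
\begin{proof}
Initial arcs of minimizers are minimizers. By proposition~\ref{minimal}, $\Min(0)$ contains $\{0\}\times[2,3]\times K$, where $K$ is the set of all the numbers $z_\eps$. This is a self-similar Cantor set, formed by two disjoint copies of itself scaled by $\rho$. Hence the product has Hausdorff dimension $1+\log2/\log(1/\rho)$ (see~\cite{Falconer}), which tends to $3/2$ as $\rho\to1/4$.
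\end{proof}

Being a geodesic is a local property, and so several copies of the construction can be placed one after another.

\begin{theorem}
\label{geodesics}
There exists a smooth sub-Riemannian structure of rank two and step five on $\Real^3$ for which the endpoints of the smooth singular geodesics issuing from the origin cover a nonempty open subset of $\Sigma$. In particular $\Hm^2(\Geo(0))>0$.
\end{theorem}
\begin{proof}
Take $\rho=1/5$, and $N$ as in proposition~\ref{minimal}. Define a new potential by formula~\eqref{potential}, with $g(y)$ and $\theta(y)$ replaced by $\sum_{j=0}^3g(y-4j)$ and $\sum_{j=0}^3\theta(y-4j)$. Given four sequences $\eps^0,\dots,\eps^3$, let $\gamma$ be the horizontal lift from the origin of
\[
x=\sum_{j=0}^3\xi_{\eps^j}(y-4j),\qquad0\le y\le15.
\]
It is a smooth singular curve.

Consider its arc over $[4j,4j+3]$. A competitor of length at most $4$ stays in the region $4j-1\le y\le4j+4$, where the structure is a translate of the one in proposition~\ref{minimal}. Since translations in $z$ are isometries, the arc is minimizing. The arcs over $[4j+2,4j+5]$, for $j\le2$, are also minimizing, because they project to straight segments. The relative interiors of all these intervals cover $[0,15]$, and so $\gamma$ is a geodesic.

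For $14\le y\le15$ the curve has $x=0$ and $z=-\sum_{k\ge N}d_k5^{-k}$, where $d_k=\eps_k^0+\dots+\eps_k^3$ is an arbitrary sequence in $\{0,1,2,3,4\}$. Therefore the initial arcs of these geodesics reach every point of
\[
\{0\}\times(14,15)\times(-5^{1-N},0).
\]
This set is open in $\Sigma$, which for $y>14$ is the plane $x=0$.
\end{proof}

\section{Conclusions}
For analytic structures in dimension three, the sets $\Sing(o)$, $\Geo(o)$ and $\Min(o)$ all have Hausdorff dimension at most one~\cite{BFPR}. We have found the optimal bounds for smooth structures: they are $2$, $2$ and $3/2$. The first two sets can have positive area, so that the Sard conjecture in dimension three is false, while it holds without further assumptions for length minimizing curves.

In our examples each sheet of the Martinet surface is smooth and transverse to the distribution. The failure comes from the infinitely many opportunities to change sheet along an arc of finite length. For minimizers these opportunities remain, but a change of height of size $\zeta$ has to be paid for by a change of length of order at least $\sqrt\zeta$, and this accounts for the exponent $3/2$.

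We have not determined whether the dimension $3/2$ is attained by a single structure. It would also be interesting to know whether the conjecture holds for distributions in quasianalytic classes, where the bump functions used here are not available.

\end{document}
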